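\documentclass[12pt,reqno]{amsart}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[margin=23mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{leftmargin=*,label=\textup{(\arabic*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem*{mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cof}{\mathcal{C}_1}
\newcommand{\qfin}{\mathcal{C}^{\mathrm{qfin}}}
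\newcommand{\ofin}{\mathcal{O}^{\mathrm{fin}}_{\kappa}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\qdim}{qdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Cofinite modules and tensor categories for principal $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the $C_1$-cofinite modules of the principal $W$-algebra of an arbitrary simple Lie algebra at every level with $k+h^\vee\notin\QQ_{\ge0}$. They are the finite-length modules with fully degenerate composition factors, and they are also the modules of finite quantum dimension. They form a rigid braided tensor category, whose Grothendieck ring we determine. At irrational levels, we prove semisimplicity and compute all fusion products.
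\end{abstract}

\maketitle

\section{Introduction}

\subsection{Degenerate fields and tensor categories}
Let $\g$ be a simple Lie algebra with Langlands dual $\check\g$, and let $\W=\W^\kappa(\g)$ be its universal principal $W$-algebra at shifted level $\kappa=k+h^\vee$. The simple $\W$-modules $L(\nu)$ depend on a continuous parameter $\nu\in\h^*$. Among them is the countable family of \emph{fully degenerate} modules, indexed by a dominant weight of $\g$ and a dominant weight of $\check\g$. These go back to Fateev and Lukyanov \cite{FL}. In $S$-duality and the quantum geometric Langlands program, they are expected to generate a braided tensor category which combines the representations of $\g$ with those of $\check\g$ \cite{CG,FG,AF}.

The intrinsic finiteness condition for fusion is $C_1$-cofiniteness, which is Nahm's quasi-rationality \cite{N,Mi}. For the Virasoro algebra, that is for $\g=\mathfrak{sl}_2$, Creutzig, Jiang, Orosz Hunziker, Ridout and Yang \cite{CJORY} proved that the $C_1$-cofinite modules are exactly the finite-length modules with degenerate composition factors. The first class is closed under fusion and the second under submodules and contragredients. Their equality therefore produces an abelian tensor category in the sense of Huang, Lepowsky and Zhang \cite{HLZ}. This strategy has since been carried out for the $N=1$ superconformal algebra \cite{CMOY}, the $\ZZ_2$-orbifold of the Heisenberg algebra \cite{ALY} and $W(2,2)$ \cite{APRY}. The Virasoro category at $\kappa=-1$ was analysed in \cite{MY}.

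The general theory has also advanced. Huang \cite{H} showed that the $C_1$-cofinite modules of any vertex operator algebra form a braided monoidal category, without asserting that it is abelian (see also \cite{MN}). McRae \cite{McR}, building on Etingof and Penneys \cite{EP}, proved rigidity for simple self-contragredient algebras, provided that this category is closed under contragredients. The work closest to ours is that of Creutzig, Dhillon and Nakatsuka \cite{CDN}. For $\g$ simply-laced and $\kappa$ irrational, they used coset realizations to compute the fusion products of fully degenerate modules.

\subsection{The problem}
These results leave open which $\W$-modules are $C_1$-cofinite. Physicists studied the question for $\mathfrak{sl}_3$ by means of explicit null vectors \cite{BW}, but we know of no classification in any rank greater than one. We also know of no computation of the fusion ring for non-simply-laced $\g$, or in higher rank at negative rational levels, where the category need not be semisimple.

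The proof in \cite{CJORY} has two ingredients. First, the $C_1$-quotient of a Virasoro Verma module is $\CC[L_{-1}]$, and any singular vector makes it finite-dimensional. Second, cofiniteness descends to submodules, which is proved using the Feigin--Fuchs embedding diagrams. In higher rank, the $C_1$-quotient of a Verma module involves as many modes as there are positive roots, and no comparable description of submodules is available.

\subsection{The main results}
We keep the plan of \cite{CJORY} and replace both ingredients. To exclude a simple module, we embed it in a Fock module and view the latter as a Verma module for the Virasoro algebra attached to one simple root. To descend to submodules, we use the braiding in place of embedding diagrams. This step adapts the counting argument of \cite{EP}, which compares $n!$ with an exponential bound.

\begin{mtheorem}
Let $\g$ be a simple Lie algebra and let $\kappa\in\CC\setminus\QQ_{\ge0}$.
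\begin{enumerate}
\item For a lower-bounded generalized $\W^\kappa(\g)$-module, the following are equivalent: it is $C_1$-cofinite; it has finite quantum dimension; it has finite length and its composition factors are fully degenerate (Theorem \ref{thm:main}).
\item These modules form a rigid braided tensor category (Theorem \ref{thm:rigid}).
\item Its Grothendieck ring is isomorphic to the subring of $\ZZ[\h^*]$ generated by the characters of the finite-dimensional $\g$-modules and those of the finite-dimensional $\check\g$-modules, the weights of the latter being multiplied by $-\kappa$. The quantum dimension is a ring homomorphism to $\ZZ$ (Theorem \ref{thm:ring}).
\item For $\kappa\notin\QQ$, the category is semisimple, with the fusion rules of $\g\oplus\check\g$ (Theorem \ref{thm:ss}).
\end{enumerate}
\end{mtheorem}

\subsection{Applications and future work}
The theorem covers every negative real $\kappa$, and so every Toda theory with real coupling. At negative rational levels, the two families of labels are no longer independent. Write $2\kappa/(\alpha_i,\alpha_i)=-p_i/q_i$ in lowest terms for each simple root $\alpha_i$. By part (1), the simple objects are indexed by the product of numerical semigroups $\prod_i(p_i\ZZ_{\ge0}+q_i\ZZ_{\ge0})$. Part (3) and Arakawa's character formula \cite{A1} then determine the composition factors of every fusion product in terms of Kazhdan--Lusztig polynomials.

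The restriction on $\kappa$ cannot simply be dropped. For $\g=\mathfrak{sl}_3$ and $\kappa=3/2$, the simple quotient of $\W$ is the singlet algebra of central charge $-2$ \cite{Wa}, which has uncountably many simple $C_1$-cofinite modules \cite{CMY}. We do not treat positive rational levels. Nor do we identify our categories, with their associators and braidings, with categories of quantum group modules.

\section{Preliminaries}

\subsection{Vertex operator algebras}
Let $V=\bigoplus_{n\ge0}V_n$ be a strongly finitely generated vertex operator algebra with $V_0=\CC\one$. By a \emph{module} we mean a lower-bounded generalized module $M=\bigoplus_hM_{[h]}$, and $M'$ denotes its contragredient. Intertwining operators may be logarithmic. They are called \emph{surjective} if their coefficients span the target.

Let $C_1(M)$ be the span of the vectors $a_{(-1)}m$ with $a$ of positive weight. It contains $a_{(-n)}m$ for all such $a$ and all $n\ge1$. Put $b(M)=\dim M/C_1(M)$, and let $\cof$ be the category of modules with $b(M)<\infty$. It is closed under quotients and extensions.

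\begin{defn}
For $0<q<1$, let $\ch_qM=\sum_h\dim M_{[h]}\,q^{\re h}\in[0,\infty]$. The \emph{quantum dimension} of $M$ is
\[
\qdim M=\liminf_{q\to1^-}\frac{\ch_qM}{\ch_qV}.
\]
\end{defn}

Clearly $\qdim M\ge\qdim N+\qdim M/N$ for every submodule $N$.

The $p$-th term of Li's filtration \cite{Li2} of $M$ is spanned by the vectors $a^1_{(-n_1-1)}\cdots a^r_{(-n_r-1)}m$ with $n_i\ge0$ and $\sum n_i\ge p$. The associated graded space $\gr V$ is a commutative differential algebra. The $\gr V$-module $\gr M$ has the same character as $M$ and is generated by any graded complement of $C_1(M)$. Hence objects of $\cof$ have finite-dimensional weight spaces, and
\begin{equation}\label{eq:qb}
\qdim M\le b(M).
\end{equation}

We will use the following identities twice. Let $\Y$ be an intertwining operator of type $\binom{Z}{X\,Y}$, let $\eta\in Z^*$, and put $\beta(x,y)=\eta(\Y(x,z)y)$. Suppose that $a\in V$ and $\gamma\in\CC$ satisfy $\eta\circ a_{(-n)}=\delta_{n,1}\gamma\,\eta$ for all $n\ge1$. The Jacobi identity gives, for $n\ge1$,
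\begin{equation}\label{eq:ward}
\begin{aligned}
\beta(a_{(-n)}x,y)&=\delta_{n,1}\gamma\,\beta(x,y)-\sum_{j\ge0}\binom{-n}{j}(-z)^{-n-j}\beta(x,a_{(j)}y),\\
\beta(x,a_{(-n)}y)&=\delta_{n,1}\gamma\,\beta(x,y)-\sum_{j\ge0}\binom{-n}{j}z^{-n-j}\beta(a_{(j)}x,y).
\end{aligned}
\end{equation}

\begin{lemma}[\cite{N}; see also \cite{Mi,McR}]\label{lem:nahm}
If $X,Y\in\cof$ and $\Y$ is surjective, then $b(Z)\le b(X)b(Y)$.
\end{lemma}
\begin{proof}
Let $\eta$ lie in the graded dual of $Z/C_1(Z)$. Each $\beta(x,y)$ is a finite sum of terms $z^s(\log z)^k$, so it can be evaluated at $z=1$. By \eqref{eq:ward} and induction on weight, $\beta|_{z=1}$ is determined by its restriction to graded complements of $C_1(X)$ and $C_1(Y)$. If $\beta|_{z=1}=0$, then all derivatives of $\beta$ vanish at $z=1$, by the $L_{-1}$-derivative property. Then $\beta=0$, and so $\eta=0$.
\end{proof}

\begin{theorem}\label{thm:general}
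\leavevmode
\begin{enumerate}
\item \textup{(Huang \cite{H})} The $P(1)$-tensor product $\boxtimes$, with the structure morphisms of \cite{HLZ}, makes $\cof$ a braided monoidal category with unit $V$.
\item \textup{(McRae \cite[Sec.~4]{McR})} Suppose that $V$ is simple and self-contragredient, and that $\cof$ is closed under contragredients and consists of finite-length modules. Then $\cof$ is rigid.
\end{enumerate}
\end{theorem}

The canonical intertwining operator into $X\boxtimes Y$ is surjective. In particular, a tensor product of surjective homomorphisms is surjective.

\subsection{Representations of principal $W$-algebras}\label{sec:W}
Let $\g$ have rank $\ell$, Cartan subalgebra $\h$, Weyl group $W$, positive roots $\Delta_+$ and simple roots $\alpha_i$. Identify $\h$ with $\h^*$ by the normalized invariant form. Write $P_+$ and $\check P_+$ for the dominant weights and coweights, and $Q$ and $\check Q$ for the root and coroot lattices. For $\lambda\in P_+$ and $\mu\in\check P_+$, let $E_\lambda$ and $\check E_\mu$ be the corresponding simple modules of $\g$ and $\check\g$. Put
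\[
\kappa_\alpha=\frac{2\kappa}{(\alpha,\alpha)},\qquad \kappa_i=\kappa_{\alpha_i},\qquad
\nu_{\lambda,\mu}=\lambda+\rho-\kappa(\mu+\check\rho),\qquad \nu_0=\nu_{0,0}.
\]
Let $\pi$ be the Heisenberg vertex algebra of $\h$ at level $\kappa$. Let $F_\nu$ be its Fock module of highest weight $\nu-\nu_0$, with top vector $v_\nu$.

The following standard facts hold for all $\kappa\ne0$; see \cite[Ch.~15]{FB} and \cite{A1,A3}.
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item\label{W1} The Miura map embeds $\W$ in $\pi$, and we give $\pi$ the conformal vector of $\W$. The algebra $\W$ is freely generated by vectors $w^1,\dots,w^\ell$ of weights $d_j\ge2$, where $\sum_j(d_j-1)=|\Delta_+|$. The image of $w^j$ in $\pi/C_2(\pi)=\CC[\h^*]$ is a basic $W$-invariant polynomial $P_j$ of degree $d_j$.
\item\label{W2} For each $i$, we have $\W\subseteq U_i:=\mathrm{Vir}_i\otimes\pi_i^\perp\subseteq\pi$. Here $\pi_i^\perp$ is the Heisenberg algebra of $\alpha_i^\perp$, and $\mathrm{Vir}_i$ is the Virasoro algebra of central charge $13-6\kappa_i-6\kappa_i^{-1}$ inside the Heisenberg algebra of $\CC\alpha_i$. For generic $\kappa$, we have $\W=\bigcap_iU_i$.
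\item\label{W3} The Zhu algebra of $\W$ is $\CC[\h^*]^W$, acting on $v_\nu$ by evaluation at $\nu$. The simple modules are thus the $L(\nu)$, and $L(\nu)\cong L(\nu')$ if and only if $\nu'\in W\nu$. The lowest conformal weight of $L(\nu)$ is $h_\nu=\bigl((\nu,\nu)-(\nu_0,\nu_0)\bigr)/2\kappa$.
\item\label{W4} (Feigin--Frenkel duality \cite{FF,AFO,AF}.) Let $r^\vee$ be the lacing number and $\check\kappa=1/(r^\vee\kappa)$. Rescaling the Heisenberg fields identifies $\W^{\check\kappa}(\check\g)$ with $\W^\kappa(\g)$, and interchanges the roles of $\lambda$ and $\mu$ in $F_{\nu_{\lambda,\mu}}$.
\end{enumerate}
These constructions are defined over $\A=\CC[t^{\pm1}]$, with $t$ in place of $\kappa$, and they commute with specialization. The automorphism $-w_0$ of $\pi$ permutes the $U_i$. It therefore preserves $\W$ for generic $\kappa$, and hence for all $\kappa$. We also have $F_\nu'\cong F_{-\nu}$.

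\begin{defn}
The \emph{fully degenerate} modules are the $L_{\lambda,\mu}=L(\nu_{\lambda,\mu})$ with $\lambda\in P_+$ and $\mu\in\check P_+$.
\end{defn}

Note that $\nu$ has the form $\nu_{\lambda,\mu}$ if and only if $\langle\nu,\check\alpha_i\rangle\in\ZZ_{\ge1}-\kappa_i\ZZ_{\ge1}$ for all $i$.

Let $\VV_\lambda$ be the affine Weyl module of level $k$ with top space $E_\lambda$. The Drinfeld--Sokolov reduction $H(M)$ of an affine module $M$ is the zeroth BRST cohomology of $M\otimes\Lambda$, where $\Lambda$ is the ghost system. Let $\xi\in\g^*$ be the principal nilpotent functional that defines the reduction, and put
\[
M_\xi=M\big/\operatorname{span}\{(a_{(-n)}-\delta_{n,1}\xi(a))m: a\in\g,\ n\ge1,\ m\in M\}.
\]
Let $\varepsilon\colon\Lambda\to\CC$ be the coefficient of the vacuum in the usual monomial basis. Define $e\colon M\otimes\Lambda\to M_\xi$ by $e(m\otimes\psi)=\varepsilon(\psi)[m]$.

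\begin{theorem}[{\cite[Sec.~4]{A2}}]\label{thm:DS}
The functor $H$ is exact on modules with a finite filtration by Weyl modules, and their BRST cohomology vanishes in nonzero degrees. For such $M$, the map $e$ induces an isomorphism $H(M)/C_1(H(M))\cong M_\xi$.
\end{theorem}

Arakawa identifies $H(M)/C_2(H(M))$ with the restriction of $M/C_2(M)$ to the Kostant slice. The last assertion is the fibre of this identification at $\xi$.

Put $T_\lambda=H(\VV_\lambda)$. Its top space is one-dimensional, and the Miura map extends to a homomorphism $T_\lambda\to F_{\nu_{\lambda,0}}$ that is bijective on top spaces. The module and this map are defined over $\A$. The weight spaces over $\A$ are free and commute with specialization, because the other cohomology groups vanish at every level. Applying \ref{W4} gives modules $\check T_\mu$ and maps $\check T_\mu\to F_{\nu_{0,\mu}}$ with the same properties. By Theorem \ref{thm:DS},
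\begin{equation}\label{eq:bT}
b(T_\lambda)=\dim E_\lambda,\qquad b(\check T_\mu)=\dim\check E_\mu .
\end{equation}

\begin{theorem}[\cite{AF}]\label{thm:AF}
If $\kappa\notin\QQ$, then $L_{\lambda,\mu}$ has a finite right resolution whose $j$-th term is the direct sum of the modules $F_{w(\lambda+\rho)-\kappa(\mu+\check\rho)}$ over the elements $w\in W$ of length $j$.
\end{theorem}

From now on, $V=\W$ unless stated otherwise, and $\kappa\notin\QQ_{\ge0}$.

\section{Equality of three categories}

Let $\qfin$ be the category of modules of finite quantum dimension. Let $\ofin$ be the category of finite-length modules with fully degenerate composition factors. By \eqref{eq:qb}, we have $\cof\subseteq\qfin$. We will show that $\qfin\subseteq\ofin\subseteq\cof$.

\subsection{Fock modules}
Determinant formulas of the kind used in the next lemma are known; see \cite{BMP} for $\mathfrak{sl}_3$. We include a proof valid for all types and levels.

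\begin{lemma}\label{lem:det}
If $\langle\nu,\check\alpha\rangle\notin\ZZ_{\ge1}-\kappa_\alpha\ZZ_{\ge1}$ for all $\alpha\in\Delta_+$, then $v_\nu$ generates $F_\nu$ as a $\W$-module.
\end{lemma}
\begin{proof}
Let $w^j_{-m}$ be the mode of $w^j$ that raises weight by $m$. Fix $n$, and apply to $v_\nu$ the ordered monomials of total weight $n$ in the $w^j_{-m}$ with $m\ge1$. Expanding in the monomial basis of $F_\nu$ gives a square matrix whose size is $p_\ell(n)$, the number of $\ell$-coloured partitions of $n$. Let $D(\nu)$ be its determinant. We show that $D$ is a nonzero multiple of
\[
\delta=\prod_{\alpha\in\Delta_+}\delta_\alpha,\qquad
\delta_\alpha(\nu)=\prod_{\substack{r,s\ge1\\ rs\le n}}\bigl(\langle\nu,\check\alpha\rangle-r+s\kappa_\alpha\bigr)^{p_\ell(n-rs)}.
\]
For $\ell=1$, this is the classical formula for the map from a Virasoro Verma module to a Fock module \cite{TK}, \cite[Ch.~8]{IK}.

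By \ref{W2}, our matrix factors through the tensor product of a $\mathrm{Vir}_i$-Verma module and a Fock module for $\pi_i^\perp$. The rank one formula gives $D=R_i\delta_{\alpha_i}$, where $R_i$ is a polynomial in the highest weights of these two modules. These weights are $\bigl(\langle\nu,\check\alpha_i\rangle^2-(1-\kappa_i)^2\bigr)/4\kappa_i$ and $(\nu-\nu_0)|_{\alpha_i^\perp}$. So $R_i$ is invariant under the simple reflection $s_i$, as is $\delta/\delta_{\alpha_i}$. Hence $D/\delta$ is $W$-invariant, and it has no pole along a hyperplane parallel to $\alpha_i^\perp$. Every root is conjugate to a simple root, so $D/\delta$ is a polynomial.

Next we bound the degree of $D$. Give degree one to the coordinates of $\nu$ and to each Heisenberg creation operator. By \ref{W1}, the operator $w^j_{-m}$ raises total degree by at most $d_j$. Its top part is multiplication by the coefficient of $z^m$ in the expression obtained from $P_j$ by replacing each $a\in\h$ with $\nu(a)+\sum_{r\ge1}a_{(-r)}z^r$.

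Consider the matrix entry indexed by a $\W$-monomial $I$ and a Heisenberg monomial $J$, having $|I|$ and $|J|$ factors. Its degree in $\nu$ is at most $d(I)-|J|$, where $d(I)$ is the sum of the $d_j$ over the factors of $I$. The total number of parts of a fixed colour, among all $\ell$-coloured partitions of $n$, is $N=\sum_{r,s\ge1}p_\ell(n-rs)$. Therefore
\[
\deg D\le N\sum_j(d_j-1)=N|\Delta_+|=\deg\delta .
\]
The part of degree $d(I)-|J|$ of an entry vanishes when $|J|<|I|$. These top parts thus form a block triangular matrix. Its diagonal blocks are tensor products of symmetric powers of the Jacobian matrix of $P_1,\dots,P_\ell$, which is generically invertible. Hence $D\ne0$.
\end{proof}

Because $\kappa\notin\QQ_{\ge0}$, we can fix a $\QQ$-linear map $\varphi\colon\CC\to\QQ$ with $\varphi(1)>0$ and $\varphi(\kappa)<0$. Call $\nu$ \emph{dominant} if $\varphi(\langle\nu,\check\alpha\rangle)\ge0$ for all $\alpha\in\Delta_+$. Every $W$-orbit contains a dominant element, and each $\nu_{\lambda,\mu}$ is dominant.

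\begin{cor}\label{cor:socle}
\leavevmode
\begin{enumerate}
\item If $\nu$ is dominant, then $v_\nu$ generates a submodule of $F_\nu$ isomorphic to $L(\nu)$.
\item The algebra $\W$ is simple and self-contragredient.
\item If a simple module is $C_1$-cofinite, then so is its contragredient.
\end{enumerate}
\end{cor}
\begin{proof}
For dominant $\nu$, Lemma \ref{lem:det} applies to $-\nu$, so $F_\nu'$ is generated by its top vector. Dually, every nonzero submodule of $F_\nu$ contains $v_\nu$. This proves (1), and also shows that $L(\nu)'\cong L(-\nu)\cong L(-w_0\nu)$. Thus $L(\nu)'$ is the twist of $L(\nu)$ by the automorphism $-w_0$, which gives (3). Taking $\nu=\nu_0$ gives (2).
\end{proof}

\subsection{Quantum dimensions}

\begin{prop}\label{prop:qdim}
Every simple module $L$ satisfies $\qdim L\ge1$. If $L$ is not fully degenerate, then $\qdim L=\infty$.
\end{prop}
\begin{proof}
The $P_j$ have nonzero Jacobian, so they and their derivatives are algebraically independent in the differential polynomial algebra $\gr\pi$. Hence $\gr\W\to\gr\pi$ is injective, and so is $\gr\W\to\gr U_i$.

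Write $L=L(\nu)\subseteq F_\nu$ with $\nu$ dominant. For the Li filtration over $\pi$, the module $\gr F_\nu$ is free on $v_\nu$. The ordered monomials in the $w^j_{(-m)}$, $m\ge1$, applied to $v_\nu$ therefore have linearly independent symbols. This gives $\ch_qL\ge q^{\re h_\nu}\ch_q\W$.

Suppose that $L$ is not fully degenerate. Then $\langle\nu,\check\alpha_i\rangle\notin\ZZ_{\ge1}-\kappa_i\ZZ_{\ge1}$ for some $i$. By the rank one case of Lemma \ref{lem:det}, the $U_i$-module $F_\nu$ is the tensor product of a Virasoro Verma module and a Fock module. As in \cite{CJORY}, its $C_1$-quotient over $U_i$ is spanned by the powers of the translation operator of $\mathrm{Vir}_i$ applied to $v_\nu$. Modulo $C_1$, these are the vectors $L_{-1}^nv_\nu$, where $L_{-1}$ is the translation operator of $\W$.

These vectors thus generate $\gr F_\nu$ over $\gr U_i$, where we now use the Li filtration over $U_i$. They generate it freely, because $\ch_qF_\nu=q^{\re h_\nu}\ch_qU_i/(1-q)$. They all lie in $L$, and applying the ordered monomials in the $w^j_{(-m)}$ to them again gives linearly independent symbols. Hence
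\[
\ch_qL\ge\frac{q^{\re h_\nu}}{1-q}\,\ch_q\W. \qedhere
\]
\end{proof}

\begin{cor}\label{cor:qfin}
\leavevmode
\begin{enumerate}
\item We have $\qfin\subseteq\ofin$.
\item If $X\in\cof$ and $X\to M$ is a surjection with $\qdim M\ge b(X)$, then it is an isomorphism.
\end{enumerate}
\end{cor}
\begin{proof}
A nonzero module has a simple subquotient, so its quantum dimension is at least $1$. The length of any module $M$ is therefore at most $\qdim M$. If this is finite, each composition factor has finite quantum dimension and so is fully degenerate. In (2), a nonzero kernel would give $\qdim X\ge b(X)+1$, contradicting \eqref{eq:qb}.
\end{proof}

\subsection{The remaining inclusion}
The next statement replaces the descent to submodules in \cite[Sec.~3]{CJORY}. We postpone its proof to Section \ref{sec:descent}.

\begin{prop}\label{prop:descent}
Let $p\colon X\to L$ be a surjection with $X\in\cof$ and $L$ simple. Then $\ker p\in\cof$.
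\end{prop}

\begin{theorem}\label{thm:main}
We have $\cof=\qfin=\ofin$.
\end{theorem}
\begin{proof}
We know that $\cof\subseteq\qfin\subseteq\ofin$. In particular, objects of $\cof$ have finite length. By Proposition \ref{prop:descent} and induction on length, all their composition factors lie in $\cof$.

Compose the maps $T_\lambda\to F_{\nu_{\lambda,0}}$ and $\check T_\mu\to F_{\nu_{0,\mu}}$ with the Heisenberg intertwining operator into $F_{\nu_{\lambda,\mu}}$. The coefficients span a $\W$-submodule containing $v_{\nu_{\lambda,\mu}}$. It lies in $\cof$, by Lemma \ref{lem:nahm} and \eqref{eq:bT}, and it has $L_{\lambda,\mu}$ as a composition factor. So $L_{\lambda,\mu}\in\cof$. As $\cof$ is closed under extensions, $\ofin\subseteq\cof$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:descent}}\label{sec:descent}
We will exhibit $\ker p$ as a quotient of a tensor product of objects of $\cof$. The module $L$ lies in $\cof$, and so does $L'$ by Corollary \ref{cor:socle}. We can therefore work in the braided monoidal category of Theorem \ref{thm:general}(1). We suppress associativity and unit isomorphisms. Since $\W\cong\W'$, the skew-symmetry and adjoint of the module vertex operator of $L$ give a nonzero morphism $\mathrm{ev}\colon L\boxtimes L'\to\W$.

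For $0\le i\le n$, let $\sigma_i$ be the positive braid on strands $0,\dots,n$ that moves strand $i$ to the front. Given $g\colon L^{\boxtimes n}\boxtimes(L')^{\boxtimes n}\to\W$, put $\tilde g=g\circ(p^{\boxtimes n}\boxtimes\id)$ and define
\begin{align*}
f^L_{i,g}&=(\id_L\boxtimes g)\circ(\sigma_i\boxtimes\id)\colon L^{\boxtimes(n+1)}\boxtimes(L')^{\boxtimes n}\to L,\\
f^X_{i,g}&=(\id_X\boxtimes\tilde g)\circ(\sigma_i\boxtimes\id)\colon X^{\boxtimes(n+1)}\boxtimes(L')^{\boxtimes n}\to X .
\end{align*}
Both are linear in $g$. By naturality of the braiding,
\begin{equation}\label{eq:nat}
p\circ f^X_{i,g}=f^L_{i,g}\circ(p^{\boxtimes(n+1)}\boxtimes\id).
\end{equation}

Define indexed families $\G_n$ of $n!$ morphisms $L^{\boxtimes n}\boxtimes(L')^{\boxtimes n}\to\W$ by
\[
\G_0=(\id_\W),\qquad
\G_{n+1}=\bigl(\mathrm{ev}\circ(f^L_{i,g}\boxtimes\id_{L'})\bigr)_{0\le i\le n,\ g\in\G_n}.
\]
As $\W$ is simple, $m$ linearly independent morphisms $Y\to\W$ give a surjection $Y\to\W^{\oplus m}$, so $m\le b(Y)$. By Lemma \ref{lem:nahm}, the span of $\G_n$ has dimension at most $(b(L)b(L'))^n$. This is less than $n!$ for large $n$. We may thus choose $n$ such that $\G_n$ is linearly independent and $\G_{n+1}$ is not.

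A nonzero morphism $f$ into $L$ is surjective, so $\mathrm{ev}\circ(f\boxtimes\id_{L'})\ne0$. A nontrivial linear relation in $\G_{n+1}$ therefore yields
\[
\sum_{j=0}^nf^L_{j,g_j}=0,
\]
where each $g_j$ is a linear combination of $\G_n$. As $\G_n$ is independent, $g_i\ne0$ for some $i$. Put $Y=X^{\boxtimes n}\boxtimes(L')^{\boxtimes n}$ and
\[
\phi=\sum_{j=0}^nf^X_{j,g_j}\circ(\sigma_i^{-1}\boxtimes\id)\colon X\boxtimes Y\to X .
\]
By \eqref{eq:nat}, the image of $\phi$ lies in $\ker p$.

The term $j=i$ of $\phi$ is $\id_X\boxtimes\tilde g_i$. In every other term, the first factor of $X\boxtimes Y$ is braided to a position where $p$ is applied. By naturality,
\[
\phi=\id_X\boxtimes\tilde g_i+\psi\circ(p\boxtimes\id_Y)
\]
for some $\psi\colon L\boxtimes Y\to X$. The morphism $\tilde g_i\colon Y\to\W$ is surjective, so choose $y$ with $\tilde g_i(y)=\one$. Let $\Y$ be the canonical intertwining operator into $X\boxtimes Y$. For $x\in\ker p$, the definition of the right unit isomorphism gives
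\[
\phi(\Y(x,z)y)=e^{zL_{-1}}x .
\]
So $x$ lies in the image of $\phi$. Thus $\ker p$ is a quotient of $X\boxtimes Y\in\cof$. \qed

\section{Tensor categories associated to principal $W$-algebras}

\subsection{Rigidity}

\begin{theorem}\label{thm:rigid}
The category $\ofin$ is an abelian rigid braided tensor category.
\end{theorem}
\begin{proof}
It is closed under submodules and quotients. It is closed under contragredients because $L_{\lambda,\mu}'\cong L_{-w_0\lambda,-w_0\mu}$. It equals $\cof$ by Theorem \ref{thm:main}. Now apply Corollary \ref{cor:socle}(2) and Theorem \ref{thm:general}.
\end{proof}

In particular, $\boxtimes$ is exact, and $K_0(\ofin)$ is a commutative ring.

\subsection{Mixed fusion products}
For a module $M$ with finite-dimensional weight spaces, let $\Tr M$ be the function that records the trace, on each $M_{[h]}$, of each product of modes of total degree zero. It is additive on exact sequences.

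By Lemma \ref{lem:det}, applied to $\pm\nu$, the module $F_\nu$ is simple for very general $\nu$. Traces on each graded piece are polynomial in $\nu$, so $\Tr F_{w\nu}=\Tr F_\nu$ for all $\nu$ and all $w\in W$. The functions $\Tr F_\nu$ for $\nu\in\h^*/W$ are linearly independent, and so are the functions $\Tr L(\nu)$. Indeed, evaluating a relation at a lowest weight of minimal real part would give a relation among distinct characters of the Zhu algebra.

Put $T_{\lambda,\mu}=T_\lambda\boxtimes\check T_\mu$, so that $T_{\lambda,0}=T_\lambda$ and $T_{0,\mu}=\check T_\mu$.

\begin{prop}\label{prop:mixed}
We have
\begin{equation}\label{eq:trace}
\Tr T_{\lambda,\mu}=\sum_{w\in W}\det(w)\Tr F_{w(\lambda+\rho)-\kappa(\mu+\check\rho)},
\end{equation}
and $\ch_qT_{\lambda,\mu}/\ch_q\W$ tends to $d=\dim E_\lambda\dim\check E_\mu$ as $q\to1^-$. If $\kappa\notin\QQ$, then $T_{\lambda,\mu}\cong L_{\lambda,\mu}$.
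\end{prop}
\begin{proof}
Suppose that $\Tr M$ equals the right side of \eqref{eq:trace}. Up to a power of $q$,
\[
\frac{\ch_qM}{\ch_q\W}=\frac{\sum_w\det(w)\,q^{-\langle w(\lambda+\rho),\mu+\check\rho\rangle}}{\sum_w\det(w)\,q^{-\langle w\rho,\check\rho\rangle}} .
\]
The denominator comes from Theorem \ref{thm:AF} with $\lambda=\mu=0$, since $\ch_q\W$ is independent of the level. By Weyl's formulas, this ratio tends to $d$.

Now work over $\A$, and put $\nu(t)=\lambda+\rho-t(\mu+\check\rho)$. The intertwining operator in the proof of Theorem \ref{thm:main} is defined over $\A$, and its exponents lie in $-\langle\lambda,\mu\rangle+\ZZ$. Let $\MM\subseteq F_{\nu(t)}$ be the $\A$-span of its coefficients. Its graded pieces are free of finite rank, as $\A$ is a principal ideal domain. For each $\tau\notin\QQ_{\ge0}$, the fibre $\MM_\tau=\MM/(t-\tau)\MM$ is the target of a surjective intertwining operator from $T_\lambda\otimes\check T_\mu$ at shifted level $\tau$. So it is a quotient of $T_{\lambda,\mu}$, and
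\[
\qdim\MM_\tau\le b(T_{\lambda,\mu})\le d
\]
by Lemma \ref{lem:nahm} and \eqref{eq:bT}.

For all but countably many $\tau$, the number $\tau$ is irrational and $\MM_\tau$ embeds in $F_{\nu(\tau)}$. Then $\MM_\tau$ contains $L(\nu(\tau))$, whose quantum dimension is $d$ by Theorem \ref{thm:AF} and the first paragraph. Any further composition factor would add at least $1$, so $\MM_\tau=L(\nu(\tau))$.

Thus $\Tr\MM_\tau$ is given by the right side of \eqref{eq:trace} for infinitely many $\tau$. The lowest weights of the Fock modules there differ by integers independent of $\tau$, and the traces on each graded piece lie in $\A$. Hence the same formula holds for $\tau=\kappa$. In particular $\qdim\MM_\kappa=d$, and $T_{\lambda,\mu}\cong\MM_\kappa$ by Corollary \ref{cor:qfin}(2). For irrational $\kappa$, Theorem \ref{thm:AF} now gives $\Tr T_{\lambda,\mu}=\Tr L_{\lambda,\mu}$, which proves the last assertion.
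\end{proof}

\subsection{Fusion of reduced Weyl modules}
Let $N_{\lambda\lambda'}^{\lambda''}$ and $\check N_{\mu\mu'}^{\mu''}$ be the tensor product multiplicities of $\g$ and $\check\g$. For $\g$ simply-laced and $\kappa$ irrational, the next result and the last assertion of Proposition \ref{prop:mixed} are in \cite{CDN}.

\begin{prop}\label{prop:weyl}
The module $T_\lambda\boxtimes T_{\lambda'}$ has a finite filtration with factors $T_{\lambda''}$, each occurring $N_{\lambda\lambda'}^{\lambda''}$ times. The analogous statement holds for $\check T_\mu\boxtimes\check T_{\mu'}$.
\end{prop}
\begin{proof}
By \ref{W4}, it suffices to prove the first statement. Let $Z$ be the Kazhdan--Lusztig tensor product of $X=\VV_\lambda$ and $Y=\VV_{\lambda'}$. It has a Weyl filtration with multiplicities $N_{\lambda\lambda'}^{\lambda''}$ \cite[Sec.~28]{KL}, \cite{Lu}. It is also the target of a surjective intertwining operator $\Y$ from $X\otimes Y$ \cite{Z}. The tensor product of $\Y$ with the vertex operator $Y_\Lambda$ of the ghosts is compatible with the BRST differential. It therefore induces an intertwining operator $\Y_H$ of type $\binom{H(Z)}{H(X)\,H(Y)}$.

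We claim that $\Y_H$ is surjective. If not, the cokernel has a nonzero $C_1$-quotient. By Theorem \ref{thm:DS}, there is then a nonzero $\eta\in(Z_\xi)^*$ with $\eta\circ e\circ\Y_H=0$. We may take $\eta$ homogeneous for the grading by generalized eigenvalues of $L_0-\check\rho_{(0)}$.

View $\eta$ as a functional on $Z$, and put $\beta(x,y)=\eta(\Y(x,z)y)$. Then $\beta\ne0$. Since $\Y$ preserves $\h$-weights, each $\beta(x,y)$ is a finite sum of terms $z^s(\log z)^k$. The identities \eqref{eq:ward} hold for $a\in\g$, with $\gamma=\xi(a)$. By induction on weight, they express every $\beta(x,y)$ as a $\CC[z^{-1}]$-linear combination of values of $\beta$ on $E_\lambda\otimes E_{\lambda'}$. So the real parts of the exponents $s$ are bounded above.

Choose $s$ with maximal real part, and then $k$, such that the coefficient $\beta_0$ of $z^s(\log z)^k$ in $\beta$ is nonzero. By maximality, the sums in \eqref{eq:ward} do not contribute to this coefficient. Thus $\beta_0$ factors through $X_\xi\otimes Y_\xi$. By Wick's theorem,
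\[
\varepsilon(Y_\Lambda(\psi,z)\psi')\in\varepsilon(\psi)\varepsilon(\psi')+z^{-1}\CC[z^{-1}].
\]
Hence, for cocycles $u\in X\otimes\Lambda$ and $u'\in Y\otimes\Lambda$ of degree zero, the coefficient of $z^s(\log z)^k$ in $\eta(e(\Y_H(u,z)u'))$ is $\beta_0(e(u),e(u'))$. By Theorem \ref{thm:DS}, the map $e$ sends these cocycles onto $X_\xi$ and $Y_\xi$. So $\beta_0=0$, a contradiction. This proves the claim.

We obtain a surjection $T_\lambda\boxtimes T_{\lambda'}\to H(Z)$, and $H(Z)$ has the stated filtration by exactness of $H$. By Proposition \ref{prop:mixed},
\[
\qdim H(Z)=\dim E_\lambda\dim E_{\lambda'}\ge b(T_\lambda\boxtimes T_{\lambda'}).
\]
The surjection is therefore an isomorphism, by Corollary \ref{cor:qfin}(2).
\end{proof}

\subsection{The Grothendieck ring}
Write $e^\nu$ for the basis elements of the group ring $\ZZ[\h^*]$, which is an integral domain. Put
\[
A_\nu=\sum_{w\in W}\det(w)e^{w\nu},\qquad
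\chi_\lambda=\frac{A_{\lambda+\rho}}{A_\rho},\qquad
\check\chi_\mu=\frac{A_{-\kappa(\mu+\check\rho)}}{A_{-\kappa\check\rho}} .
\]
Thus $\chi_\lambda$ is the character of $E_\lambda$, and $\check\chi_\mu$ is that of $\check E_\mu$ with its weights multiplied by $-\kappa$. If $\Tr M$ is a finite sum $\sum_\nu a_\nu\Tr F_\nu$, define
\[
\Ch M=\frac{1}{A_\rho A_{-\kappa\check\rho}}\sum_\nu a_\nu\sum_{w\in W}e^{w\nu}.
\]

\begin{theorem}\label{thm:ring}
The map $\Ch$ is a ring isomorphism from $K_0(\ofin)$ onto the subring of $\ZZ[\h^*]$ generated by the $\chi_\lambda$ and the $\check\chi_\mu$. For $M\in\ofin$, the limit of $\ch_qM/\ch_q\W$ as $q\to1^-$ exists and equals the sum of the coefficients of $\Ch M$.
\end{theorem}
\begin{proof}
We first show that the classes $[T_{\lambda,\mu}]$ span $K_0(\ofin)$. For irrational $\kappa$, this is part of Proposition \ref{prop:mixed}. Let $\kappa$ be negative and rational. By \eqref{eq:trace}, the module $T_{\lambda,\mu}$ contains $L_{\lambda,\mu}$ once as a composition factor, and its other factors $L_{\lambda',\mu'}$ have larger lowest weight. By \ref{W3}, this means that $\nu_{\lambda',\mu'}$ is shorter than $\nu_{\lambda,\mu}$. All these vectors lie in a fixed Euclidean lattice, so the assertion follows by induction on length.

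Hence $\Ch$ is defined on all of $K_0(\ofin)$. It is well defined and injective by the linear independence of the $\Tr F_\nu$ and of the $\Tr L(\nu)$. Formula \eqref{eq:trace} gives $\Ch T_{\lambda,\mu}=\chi_\lambda\check\chi_\mu$. Proposition \ref{prop:weyl}, together with exactness and commutativity of $\boxtimes$, gives
\begin{equation}\label{eq:product}
[T_{\lambda,\mu}]\,[T_{\lambda',\mu'}]=\sum_{\lambda'',\mu''}N_{\lambda\lambda'}^{\lambda''}\check N_{\mu\mu'}^{\mu''}\,[T_{\lambda'',\mu''}].
\end{equation}
So $\Ch$ is multiplicative and has the stated image. The last assertion holds for each $T_{\lambda,\mu}$ by Proposition \ref{prop:mixed}, and in general by additivity.
\end{proof}

\section{Semisimplicity at irrational levels}

In this section, $\kappa\notin\QQ$.

\subsection{Extensions}
We need a weak form of the linkage principle. By \cite[Sec.~7.6]{A1}, the ``$-$''-reduction functor is exact on the affine category $\mathcal O$. It sends Verma modules to Verma modules, and simple modules to simple modules or to zero. Combined with the Kac--Kazhdan theorem \cite{KK}, this shows that each composition factor of a highest-weight $\W$-module with simple quotient $L(\nu)$ can be written as $L(\nu')$ with
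\begin{equation}\label{eq:link}
\nu'\in(\nu+Q)\cap(W\nu+\kappa\check Q).
\end{equation}
Given this, the following argument is the one used for the Virasoro algebra in \cite[Sec.~5.1]{CJORY}.

\begin{lemma}\label{lem:ext}
If $L_1$ and $L_2$ are non-isomorphic fully degenerate modules, then $\Ext^1(L_1,L_2)=0$.
\end{lemma}
\begin{proof}
Suppose that $\nu=\nu_{\lambda,\mu}$ and $\nu'=w\nu_{\lambda',\mu'}$ satisfy \eqref{eq:link}. As $\kappa$ is irrational, the first condition gives $w(\mu'+\check\rho)=\mu+\check\rho$, so $w=1$ and $\mu'=\mu$. The second then gives $\lambda'+\rho\in W(\lambda+\rho)$, so $\lambda'=\lambda$. Every highest-weight module in $\ofin$ is therefore simple.

Now let $0\to L_2\to M\to L_1\to0$ be exact, and let $h_j$ be the lowest weight of $L_j$. Passing to contragredients if necessary, we may assume that $h_1-h_2\notin\ZZ_{\ge1}$. Then $M_{[h_1]}$ is killed by all lowering modes. As a module for the commutative Zhu algebra, it is either one-dimensional or has two distinct characters. So the top vector of $L_1$ lifts to a highest-weight vector of $M$. This vector generates a simple submodule, which splits the sequence.
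\end{proof}

\subsection{Fusion rules}

\begin{theorem}\label{thm:ss}
For $\kappa\notin\QQ$, the category $\ofin$ is semisimple. Its simple objects $L_{\lambda,\mu}$ are pairwise non-isomorphic, and
\[
L_{\lambda,\mu}\boxtimes L_{\lambda',\mu'}\cong\bigoplus_{\lambda'',\mu''}N_{\lambda\lambda'}^{\lambda''}\check N_{\mu\mu'}^{\mu''}\,L_{\lambda'',\mu''}.
\]
\end{theorem}
\begin{proof}
The parameters $\nu_{\lambda,\mu}$ lie in distinct $W$-orbits because $\kappa$ is irrational. A self-extension of $\W$ has no vectors of weight $1$, so $L_{-1}$ kills any weight zero lift of the vacuum. Such a vector defines a homomorphism from $\W$ \cite{Li1}, which splits the extension. With Lemma \ref{lem:ext}, this shows that $\Ext^1(\W,L)=0$ for every simple object $L$. So $\W$ is projective in $\ofin$.

By rigidity, the functor $\Hom(X,-)\cong\Hom(\W,X^*\boxtimes-)$ is then exact for every object $X$, where $X^*$ is the dual of $X$. Thus the category is semisimple. The fusion rules follow from \eqref{eq:product} and Proposition \ref{prop:mixed}.
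\end{proof}

\end{document}
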